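# Detecting Gaussian multiplicative chaos in white noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study when a Gaussian multiplicative chaos on the unit cube of $\mathbb R^d$ can be detected with certainty from one observation in additive white noise. The signal is not Gaussian and has infinite energy. In the real case the likelihood ratio also has infinite second moment, so the classical criteria for absolute continuity do not apply. We settle the problem for every subcritical complex parameter $\gamma+i\beta$ with $\gamma,\beta\ge0$, including the points on the detection boundary. The law of the observation is equivalent to that of white noise if $\gamma^2+\beta^2<d/2$ and $(\sqrt{2d}-\gamma)^2\ge d+\beta^2$, and is singular otherwise. The first condition is the one for a Gaussian signal with the same covariance. The second comes from the highest peaks of the chaos. In particular, Brownian motion plus an independent real chaos measure is equivalent to Brownian motion exactly when $\gamma\le\sqrt2-1$. For a chaos with a small-scale cutoff we also find the smallest detectable amplitude. A multiscale chi-square test attains its order in the dense regime, and a Max Test attains its exponent in the sparse regime.

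## 1. Introduction

Deciding whether a random signal in Gaussian noise can be detected without error is one of the basic problems of detection theory. For Gaussian signals the answer follows from the dichotomy of Feldman (1958) and Hájek (1958), made explicit by Shepp (1966). A centered Gaussian signal escapes perfect detection in white noise exactly when its covariance kernel is square integrable. Cheridito (2001) proved that Brownian motion plus an independent fractional Brownian motion of index $H>1/2$ is equivalent to Brownian motion exactly when $H>3/4$.

Much less is known for non-Gaussian signals. Finite energy is sufficient for absolute continuity [Kailath and Zakai (1971)], and so is a bounded second moment of the likelihood ratio [Ingster and Suslina (2003)]. Shamov (2016) showed that absolute continuity is equivalent to the existence of a multiplicative chaos on the space of signals, but this still has to be decided model by model. One example is the randomly started drift of Davis and Monroe (1984), settled by Yaskov (2022, 2024). Another is the occupation measure of planar Brownian motion [Quastel, Ramírez and Virág (2025)].

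In this paper the signal is a Gaussian multiplicative chaos [Kahane (1985)], the standard model of an intermittent field in turbulence, finance and random geometry [Rhodes and Vargas (2014)]. Formally, it is the real part of a renormalized exponential $e^{\gamma X+i\beta Y}$ of log-correlated Gaussian fields. The case $\beta=0$ gives a random measure, and the case $\gamma=0$ gives the renormalized cosine of the sine-Gordon model.

For example, take $d=1$, $\beta=0$ and $0<\gamma<\sqrt2$. One observes $W_x+\theta M[0,x]$ for $0\le x\le1$, where $W$ is a Brownian motion and $M$ is an independent chaos measure. Since $M$ is singular, the drift has infinite energy. Since $M[0,1]$ has only finitely many moments, the likelihood ratio of the endpoint alone has infinite second moment. Both sufficient conditions therefore fail for all $\gamma$ and $\theta\neq0$. We are not aware of an earlier result that decides whether such a drift can be hidden.

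Our main result is the complete detection boundary. It is described by two exponents,

$$
\rho_1=\gamma^2+\beta^2-\frac d2,\qquad \rho_2=\beta^2+d-(\sqrt{2d}-\gamma)^2. \tag{1.1}
$$

First, if $\rho_1<0$ and $\rho_2\le0$, the law of the observation is equivalent to that of the noise, however large the amplitude. For all other subcritical parameters the two laws are singular, however small the amplitude.

Second, when the chaos is cut off at scale $e^{-T}$, the same exponents give the smallest detectable amplitude $\theta$ in the singular phase. Put

$$
\gamma_0=\tfrac12(\sqrt2-1)\sqrt d .
$$

In the *dense regime* $\gamma<\gamma_0$, the boundary is $\theta^4\int_0^Te^{2\rho_1t}dt\asymp1$. In the *sparse regime* $\gamma\ge\gamma_0$, it is $\theta^2=e^{-\rho_2T+o(T)}$ when $\rho_2>0$.

It is useful to compare this with the Gaussian theory. The covariance of the signal, when it exists, behaves like $|x-y|^{-\gamma^2-\beta^2}$. A Gaussian signal with this covariance is hidden exactly when $\rho_1<0$, which for $\beta=0$ means $\gamma<\sqrt{d/2}$. The real chaos is hidden only up to $\gamma=(\sqrt2-1)\sqrt d$, and it is still hidden at that value. The division into a dense and a sparse regime parallels the detection of sparse normal means [Ingster (1997), Donoho and Jin (2004)]. Here the sparsity is produced by the intermittency of the signal.

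The lower bounds use Ingster's truncated second moment method. We truncate on a barrier event, as is customary for log-correlated fields [Duplantier et al. (2014), Berestycki (2017)]. The main step is to bound an exponential moment of the inner product of two independent copies of the chaos. We do this with an exponential supermartingale containing a Riccati-type correction, a device familiar from branching and affine processes.

Section 2 defines the model, and Section 3 gives the nondetectability result. Section 4 introduces the two tests. Sections 5 and 6 give the detection boundary for the limiting chaos and for the chaos with a cutoff. Section 7 discusses what remains open. The proofs are collected in the Appendix.

## 2. Preliminaries

Let $D=[0,1]^d$. Let $k$ be a smooth, radial, nonnegative, positive definite function on $\mathbb R^d$ with $k(0)=1$ and $k(x)=0$ for $|x|\ge1$. Fix $\eta_1\in[0,1]$ and $\eta_2>0$, and put

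$$
k_t(x)=k(e^{t^*}x),\qquad\text{where } t^*\ge0 \text{ solves }\ t^*-\frac{\eta_1}{\eta_2}(1-e^{-\eta_2t^*})=t .
$$

Since $t\le t^*\le t+\eta_1/\eta_2$,

$$
0\le k_t\le1,\qquad k_t(x)=0\ \text{ for }|x|\ge e^{-t},\qquad 1-k_t(x)\le Ce^{2t}|x|^2. \tag{2.1}
$$

Let $X_t(x)$ and $Y_t(x)$ be continuous, centered, jointly Gaussian fields with

$$
\mathbb E X_s(x)X_t(y)=\mathbb E Y_s(x)Y_t(y)=\int_0^{s\wedge t}k_u(x-y)\,du .
$$

Their cross-covariance is $\varrho$ times this expression, for some $\varrho\in[-1,1]$. Thus $\varrho=0$ gives independent fields and $\varrho=1$ gives $X=Y$. These are the almost $\star$-scale invariant fields of Junnila, Saksman and Webb (2019), in the parametrization of Lacoin (2022). They have independent increments in $t$. We write $(\mathcal F_t)$ for their filtration, with the usual augmentation.

Fix $\gamma,\beta\ge0$ and a continuous, nowhere vanishing function $g:D\to\mathbb C$ that is real if $\beta=0$. Define

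$$
\Gamma_t=\gamma X_t+i\beta Y_t,\qquad U_t(x)=g(x)\exp\Big\{\Gamma_t(x)-\tfrac12\mathbb E\,\Gamma_t(x)^2\Big\},\qquad S_t=\operatorname{Re}U_t .
$$

For each $x$, the process $U_t(x)$ is a martingale, and $|U_t|=|g|\exp\{\gamma X_t-(\gamma^2-\beta^2)t/2\}$.

We assume throughout that $(\gamma,\beta)$ is *subcritical*. This means that for some $p\in(1,2]$,

$$
\zeta(p):=dp-\tfrac12\gamma^2p(p-1)-\tfrac12\beta^2p>d. \tag{2.2}
$$

This is the inner phase I of Lacoin, Rhodes and Vargas (2015). It is the union of the regions $\{\gamma^2+\beta^2<d\}$ and $\{\gamma\ge\sqrt{d/2},\ \gamma+\beta<\sqrt{2d}\}$. In particular, $\gamma<\sqrt{2d}$.

For every bounded Borel function $f$ on $D$, the martingale $U_t(f)=\int_DfU_t\,dx$ converges almost surely and in $L^p$ (Lemma A.2). Its limit $U_\infty(f)$ defines the chaos, and $S_\infty=\operatorname{Re}U_\infty$.

Let $W$ be a real white noise on $D$, independent of $(X,Y)$. For an amplitude $\theta>0$ and a cutoff $T\in(0,\infty]$, we test

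$$
H_0:\ Z=W\qquad\text{versus}\qquad H_1:\ Z=W+\theta S_T . \tag{2.3}
$$

The observation is the family $Z(f)$ indexed by bounded Borel functions, with the product $\sigma$-field. We write $\mathsf P_0$ and $\mathsf P_T$ for its laws under $H_0$ and $H_1$.

The risk of a test is the sum of its two error probabilities. The smallest risk equals $1-\|\mathsf P_0-\mathsf P_T\|_{\mathrm{TV}}$. A sequence of tests is *asymptotically powerful* if its risk tends to $0$. We say that all tests are *asymptotically powerless* if the smallest risk tends to $1$.

Besides textbook facts, we use one external result. It concerns the field

$$
V_t(x)=X_t(x)-\sqrt{2d}\,t .
$$

**Fact 2.1** [Lacoin (2022), Proposition 2.4; see also Duplantier et al. (2014)]. *Almost surely, $\max_{x\in D}V_t(x)\to-\infty$ as $t\to\infty$.*

### 2.1. Notation

The inner product and norm of $L^2(D)$ are $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$, and $[\,\cdot\,]_t$ denotes quadratic variation. Primes denote an independent copy of $(X,Y)$ and the fields built from it.

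Let $\mathcal D_j$ be the family of dyadic cubes of side $2^{-j}$ in $D$. Let $\Pi_j$ be the orthogonal projection onto the functions that are constant on these cubes. For $B\in\mathcal D_j$, put

$$
\bar Z(B)=2^{dj/2}Z(\mathbf 1_B),\qquad \bar S_T(B)=2^{dj/2}S_T(\mathbf 1_B).
$$

Constants $c,C$ may change from line to line. They may depend on the fixed parameters of the model and of the statement at hand, but not on $\theta$ or on the scales.

We also use the function

$$
\chi(\alpha)=4\alpha^2-4\alpha\sqrt{2d}+d .
$$

It is positive on $[0,\gamma_0)$ and vanishes at $\gamma_0$. From (1.1),

$$
\chi(\gamma)=2\rho_1-2\rho_2,\qquad |U_t|^2=|g|^2e^{2\gamma V_t+(\rho_2+d)t}. \tag{2.4}
$$

## 3. Nondetectability of the chaos

**Theorem 3.1.** *If $\rho_1<0$ and $\rho_2\le0$, then $\mathsf P_\infty$ and $\mathsf P_0$ are equivalent for every $\theta>0$.*

The two conditions have an intuitive meaning. On a cube of side $e^{-t}$ around $x$, the squared signal-to-noise ratio is of order $\theta^2e^{-dt}|U_t(x)|^2$. The sum of these ratios over all cubes is small compared with the fluctuations of a chi-square statistic when $\rho_1<0$. By (2.4) and Fact 2.1, the largest ratio tends to $0$ when $\rho_2\le0$. The theorem says that no other feature of the chaos gives it away.

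All our lower bounds come from the following proposition. For $0\le s<T\le\infty$ and $m\in\mathbb R$, define the barrier event

$$
E(s,T,m)=\{V_t(x)\le m\ \text{ for all }x\in D\text{ and all finite }t\in[s,T]\}.
$$

For $0\le\alpha\le\gamma$, put

$$
A_t=e^{dt}\int_De^{2\alpha(V_t(x)+V_t'(x))}\,dx .
$$

This quantity measures how strongly the peaks of the two copies overlap.

**Proposition 3.2.** *There is a constant $C_0$ with the following property. Let $0\le s<T<\infty$, $m\in\mathbb R$ and $0\le\alpha\le\gamma$. Suppose that a continuously differentiable function $\phi\ge0$ satisfies, on $[s,T]$,*

$$
\dot\phi(t)+\chi(\alpha)\phi(t)+C_0\Big\{\theta^4e^{2\rho_2t+4(\gamma-\alpha)m}+\phi(t)^2e^{4\alpha m}\Big\}\le0 . \tag{3.1}
$$

*Then, with $E=E(s,T,m)$,*

$$
\mathbb E\big[e^{\theta^2\langle S_T,S_T'\rangle}\mathbf 1_{E}\mathbf 1_{E'}\big]\le\mathbb E\big[e^{\theta^2\langle S_s,S_s'\rangle+\phi(s)A_s}\,\mathbf 1\{\max\nolimits_D(V_s\vee V_s')\le m\}\big]. \tag{3.2}
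$$

## 4. Tests

Both tests use only the values of $Z$ on dyadic cubes, down to a level $J$.

### 4.1. The multiscale chi-square test

Assume $\rho_1\ge0$. Put $I_J=\sum_{j=1}^J2^{2\rho_1j}$ and $w_j=2^{\rho_1j}/\sqrt{I_J}$, so that $\sum_jw_j^2=1$. Define

$$
\mathsf Q_J=\sum_{j=1}^Jw_j\,2^{-dj/2}\sum_{B\in\mathcal D_j}\big(\bar Z(B)^2-1\big).
$$

The test rejects when $\mathsf Q_J>\theta I_J^{1/4}$. Combining the scales in this way is what allows it to reach the case $\rho_1=0$.

### 4.2. The Max Test

The Max Test rejects when $\max_{B\in\mathcal D_J}|\bar Z(B)|>J$.

### 4.3. Power

The signal oscillates, so large values of $|U_t|$ need not produce large values of $S_T$ on cubes. The next proposition shows that they do.

**Proposition 4.1.** *The following limits hold as $j\to\infty$, uniformly in $T\in[j\log2,\infty]$.*

1. *If $\gamma<\sqrt{d/2}$, there is an almost surely positive random variable $\xi$, not depending on $j$ or $T$, such that*
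$$
\mathbb P\Big(\sum_{B\in\mathcal D_j}\bar S_T(B)^2\ge\xi\,2^{(\gamma^2+\beta^2)j}\Big)\to1 .
$$

2. *For every $\varepsilon>0$,*
$$
\mathbb P\Big(\max_{B\in\mathcal D_j}\bar S_T(B)^2\ge2^{(\rho_2-\varepsilon)j}\Big)\to1 .
$$

**Theorem 4.2.** *Let $J\to\infty$. Allow $\theta$ and $T\in[J\log2,\infty]$ to depend on $J$.*

1. *If $\gamma<\sqrt{d/2}$, $\rho_1\ge0$ and $\theta^4I_J\to\infty$, the multiscale chi-square test is asymptotically powerful.*
2. *If $\theta^22^{(\rho_2-\varepsilon)J}\to\infty$ for some $\varepsilon>0$, the Max Test is asymptotically powerful.*

## 5. Detection boundary for the limiting chaos

**Theorem 5.1.** *Let $(\gamma,\beta)$ be subcritical and let $\theta>0$.*

1. *If $\gamma^2+\beta^2<d/2$ and $(\sqrt{2d}-\gamma)^2\ge d+\beta^2$, then $\mathsf P_\infty$ and $\mathsf P_0$ are equivalent.*
2. *Otherwise they are mutually singular, already on the $\sigma$-field generated by the dyadic cubes.*

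The boundary does not depend on $\theta$, $g$, $k$ or $\varrho$. It consists of an arc of a circle and an arc of a hyperbola, which meet at $\gamma=\gamma_0$. The circular arc, including the corner, is detectable. The rest of the hyperbolic arc is not.

**Example 1** (Real chaos). For $\beta=0$, the laws are equivalent exactly when $\gamma\le(\sqrt2-1)\sqrt d$. In particular, if $d=1$ and $0<\gamma\le\sqrt2-1$, Brownian motion plus any multiple of the continuous, singular, increasing process $M[0,x]$ has a law equivalent to Wiener measure.

**Example 2** (Imaginary chaos). For $\gamma=0$, the laws are equivalent exactly when $\beta^2<d/2$.

**Remark 5.2.** The weight $g$ may be random, provided it is independent of $(X,Y,W)$. Indeed, equivalence is preserved under mixing, and the tests do not depend on $g$. Theorem 5.1 therefore covers the chaos of any field that is the sum of an almost $\star$-scale invariant field and an independent Hölder continuous Gaussian field. Aru, Jego and Junnila (2022) show that non-degenerate log-correlated fields with a sufficiently regular covariance have this form on compact subsets of their domain. For the real chaos of the planar Gaussian free field, on a square inside its domain, the threshold is $\gamma=2-\sqrt2$.

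**Remark 5.3.** The likelihood ratio on $\mathcal D_J$ is

$$
\mathcal Z_J=\mathbb E\big[\exp\{\theta W(\Pi_JS_\infty)-\tfrac12\theta^2\|\Pi_JS_\infty\|^2\}\,\big|\,W\big].
$$

This is the partition function of the chaos in a random external field. By Theorem 5.1, the martingale $\mathcal Z_J$ converges in $L^1$ to a positive limit in case 1, and almost surely to $0$ in case 2. Limits of this kind are usually constructed by $L^2$ expansions [Caravenna, Sun and Zygouras (2017), Bowditch and Sun (2022)]. For the real chaos with $\gamma>0$, no $\mathcal Z_J$ belongs to $L^2$.

## 6. Detection boundary in the presence of a cutoff

We now let $T\to\infty$ with $\theta=\theta_T$, and take $J=\lfloor T/\log2\rfloor$ in the tests.

### 6.1. Dense regime $(\gamma<\gamma_0)$

Here $\rho_2<\rho_1$ by (2.4), so the limiting chaos is detectable exactly when $\rho_1\ge0$.

**Theorem 6.1.** *Suppose that $\gamma<\gamma_0$ and $\rho_1\ge0$. Put $I(T)=\int_0^Te^{2\rho_1t}dt$.*

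1. *If $\theta^4I(T)\to0$, all tests are asymptotically powerless.*
2. *If $\theta^4I(T)\to\infty$, the multiscale chi-square test is asymptotically powerful.*

### 6.2. Sparse regime $(\gamma\ge\gamma_0)$

**Theorem 6.2.** *Suppose that $\gamma\ge\gamma_0$ and $\rho_2>0$.*

1. *If $T\theta^2e^{\rho_2T}\to0$, all tests are asymptotically powerless.*
2. *If $\theta^2e^{(\rho_2-\varepsilon)T}\to\infty$ for some $\varepsilon>0$, the Max Test is asymptotically powerful.*

The transition between the two regimes occurs at the same value $\gamma_0$ for every $\beta$.

## 7. Discussion

A subcritical chaos is hidden in white noise unless its total energy or its highest peak reveals it. Theorem 5.1 decides every subcritical parameter. It does not treat the frontier of the subcritical region or the critical chaos.

For the problem with a cutoff, we obtain the exact order of the boundary in the dense regime, but only its exponent in the sparse regime. The corner $\gamma=\gamma_0$, $\rho_1=\rho_2=0$ is not covered by Section 6. The exact order in the sparse regime should involve the logarithmic correction to the maximum of $X_T$, and we leave it open.

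## Appendix: Proofs

### A.1. Preliminary estimates

Let $h_t(x)$ be an adapted, locally bounded, complex field. The real and imaginary parts of $\int_D\int_0^th_u(x)\,dX_u(x)\,dx$ are continuous local martingales. By (2.1), the time derivatives of their quadratic variations are at most

$$
C\iint_{D^2}|h_t(x)|\,|h_t(y)|\,k_t(x-y)\,dx\,dy\le Ce^{-dt}\int_D|h_t(x)|^2dx . \tag{A.1}
$$

The same bound holds with $Y$ or $\Gamma$ in place of $X$. Note also that $dU_t(x)=U_t(x)\,d\Gamma_t(x)$.

**Lemma A.1.** *Fix $\alpha\ge0$ and $\lambda>0$. Let $0\le s\le t$ and $0<\ell\le\sqrt d$. Let $B\subset D$ have diameter at most $\ell e^{-t}$, and let $x\in B$. Put*

$$
\Delta(y)=(\Gamma_t-\Gamma_s)(y)-(\Gamma_t-\Gamma_s)(x).
$$

*Then*

$$
\mathbb E\Big[e^{\alpha(X_t-X_s)(x)-\alpha^2(t-s)/2}\exp\big\{\lambda\sup_B|\Delta|\big\}\Big]\le e^{C\ell}.
$$

*Proof.* By (2.1), $\mathbb E|\Delta(y)-\Delta(z)|^2\le Ce^{2t}|y-z|^2$. Also $\Delta(x)=0$. Dudley's bound gives $\mathbb E\sup_B|\Delta|\le C\ell$. Gaussian concentration then gives

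$$
\mathbb E\exp\{\lambda\sup_B|\Delta|\}\le\exp(C\lambda\ell+C\lambda^2\ell^2).
$$

By the Cameron–Martin formula, the exponential tilt in the statement only adds to $\Delta(y)$ the deterministic shift

$$
\alpha(\gamma+i\varrho\beta)\int_s^t\{k_u(y-x)-1\}\,du .
$$

Its modulus is at most $C\ell^2$. ∎

The next lemma is a local form of the moment bound of Lacoin, Rhodes and Vargas (2015). We include a proof to cover our setting.

**Lemma A.2.** *Let $p$ satisfy (2.2). Let $B\subset D$ be a cube of side at most $e^{-s}$, and let $|f|\le\mathbf 1_B$. For $s\le t\le\infty$,*

$$
\mathbb E\big[|U_t(f)|^p\,\big|\,\mathcal F_s\big]\le Ce^{-dps}\sup_B|U_s|^p,\qquad \mathbb E|U_t(f)|^p\le Ce^{-\zeta(p)s}.
$$

*Proof.* Let $r\ge s$, and let $Q$ be a cube of side at most $e^{-r}$. Lemma A.1 with $\alpha=p\gamma$ and $\lambda=p$ gives

$$
\mathbb E\big[\sup_Q|U_r|^p\,\big|\,\mathcal F_s\big]\le Ce^{(dp-\zeta(p))(r-s)}\sup_Q|U_s|^p . \tag{A.2}
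$$

Let $t<\infty$. For each integer $n\ge0$, divide $B$ into at most $Ce^{dn}$ cubes $Q$ of side at most $e^{-s-n}$. The Burkholder–Davis–Gundy inequality, (A.1) and the subadditivity of $z\mapsto z^{p/2}$ give

$$
\mathbb E\big[|U_t(f)-U_s(f)|^p\,\big|\,\mathcal F_s\big]\le C\sum_{n\ge0}\sum_Q\mathbb E\Big[\Big(\int_{s+n}^{s+n+1}e^{-du}\int_Q|U_u|^2\,dx\,\mathrm du\Big)^{p/2}\,\Big|\,\mathcal F_s\Big].
$$

For $u\in[s+n,s+n+1]$ we have $\mathbb E[|U_u(x)|^2\mid\mathcal F_{s+n}]\le C|U_{s+n}(x)|^2$. By Jensen's inequality given $\mathcal F_{s+n}$, followed by (A.2), each summand is at most

$$
Ce^{-dp(s+n)}e^{(dp-\zeta(p))n}\sup_B|U_s|^p .
$$

The whole sum is therefore at most $Ce^{-dps}\sup_B|U_s|^p\sum_ne^{(d-\zeta(p))n}$, and the series converges. Since $|U_s(f)|\le e^{-ds}\sup_B|U_s|$, the first inequality follows for finite $t$.

Taking $s=0$ shows that $U_t(f)$ is bounded in $L^p$. Hence it converges, and the inequality extends to $t=\infty$. The second inequality follows from the first and from (A.2) applied between times $0$ and $s$. ∎

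For $0\le\alpha<\sqrt{2d}$, put

$$
M_t(x)=e^{\alpha X_t(x)-\alpha^2t/2},\qquad M_t(B)=\int_BM_t\,dx .
$$

Lemma A.2 applies to $M$, with $(\gamma,\beta,g)=(\alpha,0,1)$ and any exponent $q\in(1,2]$ such that $\alpha^2q<2d$. The limit $M_\infty(D)$ thus has mean $1$. The event that it vanishes is a tail event of the independent increments of $X$. Hence $M_\infty(D)>0$ almost surely.

### A.2. Proof of Proposition 3.2

Put $N_t=\langle S_t,S'_t\rangle$. The two copies are independent, so $N$ is a continuous local martingale in their joint filtration, with

$$
dN_t=\operatorname{Re}\int_D\big(S_t'U_t\,d\Gamma_t+S_tU'_t\,d\Gamma'_t\big)\,dx .
$$

Itô's formula gives $dA_t=\chi(\alpha)A_t\,dt+dK_t$, where

$$
dK_t=2\alpha e^{dt}\int_De^{2\alpha(V_t+V'_t)}(dX_t+dX'_t)\,dx .
$$

Work on the event $\{\max_D(V_s\vee V'_s)\le m\}$. Let $\tau$ be the minimum of $T$ and the first time after $s$ at which $\max_D(V_t\vee V'_t)>m$. For $s\le t\le\tau$, (A.1) and (2.4) give

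$$
\frac{d[N]_t}{dt}\le Ce^{-dt}\int_D|U_t|^2|U_t'|^2dx\le Ce^{2\rho_2t}e^{dt}\int_De^{2\gamma(V_t+V'_t)}dx\le C_0e^{2\rho_2t+4(\gamma-\alpha)m}A_t
$$

and

$$
\frac{d[K]_t}{dt}\le Ce^{dt}\int_De^{4\alpha(V_t+V'_t)}dx\le C_0e^{4\alpha m}A_t .
$$

These two inequalities define $C_0$.

Put $\Psi_t=\theta^2N_t+\phi(t)A_t$. The drift of $e^{\Psi_t}$, divided by $e^{\Psi_t}$, equals

$$
\{\dot\phi+\chi(\alpha)\phi\}A_t+\frac12\frac{d[\Psi]_t}{dt}\le\{\dot\phi+\chi(\alpha)\phi\}A_t+\theta^4\frac{d[N]_t}{dt}+\phi^2\frac{d[K]_t}{dt}.
$$

By (3.1), this is nonpositive on $[s,\tau]$. Hence $e^{\Psi_{t\wedge\tau}}$, $t\ge s$, is a nonnegative local supermartingale. Its initial value is bounded on the event we are working on, so it is a supermartingale.

On $E\cap E'$ we have $\tau=T$ and $\Psi_T\ge\theta^2N_T$. This proves (3.2). ∎

We apply the proposition through the following identity. Let $F$ be an event determined by $(X,Y)$, and let $T<\infty$. The measure $\mathbb P(W+\theta S_T\in\cdot\,;F)$ has density

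$$
L=\mathbb E\big[\mathbf 1_F\exp\{\theta W(S_T)-\tfrac12\theta^2\|S_T\|^2\}\,\big|\,W\big]
$$

with respect to $\mathsf P_0$. By Fubini's theorem,

$$
\mathbb EL=\mathbb P(F),\qquad \mathbb EL^2=\mathbb E\big[e^{\theta^2\langle S_T,S_T'\rangle}\mathbf 1_F\mathbf 1_{F'}\big]. \tag{A.3}
$$

### A.3. Proof of Theorem 3.1

Take $\alpha=\gamma$ and $\phi(t)=ae^{2\rho_2t}$, where $a=C_0\theta^4/|\rho_1|$. By (2.4), $\dot\phi+\chi(\gamma)\phi=2\rho_1\phi$. Since $\rho_2\le0$, condition (3.1) holds for all $t\ge s$ as soon as

$$
C_0\,a\,e^{2\rho_2s+4\gamma m}\le|\rho_1| . \tag{A.4}
$$

If $\gamma>0$, fix $m$ so negative that (A.4) holds for all $s\ge0$. If $\gamma=0$, then $\rho_2=\beta^2-d<0$. In that case take $m=0$, and (A.4) holds for all large $s$.

Let $F_s=E(s,\infty,m)$. These events increase with $s$, and $\mathbb P(F_s)\to1$ by Fact 2.1.

Fix $s$ satisfying (A.4). By (2.4), the right side of (3.2) is a finite constant $R_s$, and it does not depend on $T$. Let $\Phi$ be a bounded continuous function of finitely many coordinates of the observation. By (A.3) and the Cauchy–Schwarz inequality, for every finite $T>s$,

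$$
\mathbb E\big[|\Phi(W+\theta S_T)|\mathbf 1_{F_s}\big]\le\big\{R_s\,\mathbb E\Phi(W)^2\big\}^{1/2}.
$$

Letting $T\to\infty$ gives the same inequality for $S_\infty$. The functions $\Phi$ are dense in $L^2(\mathsf P_0+\mathsf P_\infty)$. Hence, for every measurable set $G$,

$$
\mathbb P(W+\theta S_\infty\in G;\,F_s)\le\{R_s\,\mathsf P_0(G)\}^{1/2}.
$$

Letting $s\to\infty$ shows that $\mathsf P_\infty\ll\mathsf P_0$.

Both laws are quasi-invariant under translation by a bounded function. This follows from the Cameron–Martin theorem, applied conditionally on the signal in the case of $\mathsf P_\infty$. The set where $d\mathsf P_\infty/d\mathsf P_0$ vanishes is therefore invariant under these translations, up to $\mathsf P_0$-null sets. It is thus a tail event of the independent Haar coefficients of $W$. It cannot have probability $1$, so it has probability $0$. ∎

### A.4. Proof of Proposition 4.1

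Fix $\alpha\in[0,\sqrt{2d})$ and the corresponding field $M_t$. Let $b\ge0$ be a constant to be chosen, and put $t_j=j\log2-b$. Let $B_j(x)$ be the cube of $\mathcal D_j$ that contains $x$. For $T\in[t_j,\infty]$, define

$$
R(x)=\frac{2^{dj}S_T(\mathbf 1_{B_j(x)})}{|U_{t_j}(x)|},\qquad G=\int_D\mathbf 1\{|R(x)|\ge\tfrac18\}\,M_{t_j}(x)\,dx .
$$

We first prove that, for suitable $b$ and some $c_*>0$,

$$
\mathbb P\{G\ge c_*M_\infty(D)\}\to1\quad\text{as }j\to\infty,\ \text{uniformly in }T\ge t_j. \tag{A.5}
$$

*Step 1: the conditional mean.* Fix $s=i\log2$, where $i$ is a positive integer, and take $j$ so large that $t_j\ge s$. For $x\in D$, write

$$
\hat{\mathbb E}[\,\cdot\,]=\mathbb E\big[\,\cdot\ M_{t_j}(x)/M_s(x)\,\big|\,\mathcal F_s\big],
$$

and let $\hat{\mathbb P}$ be the corresponding probability. Put

$$
\omega_j=\sup_{|y-z|\le\sqrt d\,2^{-j}}\Big|\frac{U_s(y)}{U_s(z)}-1\Big|,\qquad \Omega=\sup_{y\in B_j(x)}\Big|\frac{U_{t_j}(y)}{U_{t_j}(x)}-1\Big| .
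$$

Since $U_s$ is continuous and nowhere zero, $\omega_j\to0$ almost surely. With $\Delta$ as in Lemma A.1 for $t=t_j$,

$$
1+\Omega\le(1+\omega_j)\exp\{\sup_{B_j(x)}|\Delta|\}.
$$

That lemma applies with $\ell=\sqrt d\,e^{-b}$. Choose $b$ so that its bound for $\lambda=1$ is at most $1.1$. On the event $\{\omega_j\le0.1\}$ we then have

$$
\hat{\mathbb E}\,\Omega\le\tfrac14,\qquad \hat{\mathbb E}(1+\Omega)^p\le C .
$$

The tilt is $\mathcal F_{t_j}$-measurable, so it does not affect conditional expectations given $\mathcal F_{t_j}$. By the martingale property,

$$
\big|\mathbb E[R(x)\mid\mathcal F_{t_j}]-\cos\arg U_{t_j}(x)\big|\le\Omega .
$$

If $\beta=0$, the cosine equals $\pm1$. If $\beta>0$, then under $\hat{\mathbb P}$ the argument is a Gaussian variable of variance $\beta^2(t_j-s)$, taken modulo $2\pi$. The mean of $|\cos\arg U_{t_j}(x)|$ then tends to $2/\pi$, uniformly in the mean of this Gaussian variable. In both cases it is at least $1/2$ for all $j$ larger than a deterministic $j_0(s)$.

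It follows that $\hat{\mathbb E}|R(x)|\ge1/4$ on $\{\omega_j\le0.1\}$ for $j\ge j_0(s)$. On the other hand, Lemma A.2 at time $t_j$ gives

$$
\mathbb E\big[|R(x)|^p\mid\mathcal F_{t_j}\big]\le Ce^{dpb}(1+\Omega)^p,
$$

and hence $\hat{\mathbb E}|R(x)|^p\le C$. By Hölder's inequality,

$$
\tfrac14\le\tfrac18+C\,\hat{\mathbb P}\{|R(x)|\ge\tfrac18\}^{1-1/p}.
$$

So the last probability is at least $3c_*$, for a constant $c_*>0$ that does not depend on $s$, $j$, $T$ or $x$. Integrating over $x$, we obtain

$$
\mathbb E[G\mid\mathcal F_s]\ge3c_*M_s(D)\qquad\text{on }\{\omega_j\le0.1\},\ \text{for }j\ge j_0(s). \tag{A.6}
$$

*Step 2: concentration.* Write $G=\sum_{Q\in\mathcal D_i}G_Q$, where $G_Q$ is the integral over $Q$. Then $0\le G_Q\le M_{t_j}(Q)$. Moreover, $G_Q$ is determined by $\mathcal F_s$ and by the increments of $(X,Y)$ on $Q$ after time $s$.

Split $\mathcal D_i$ into $2^d$ classes so that distinct cubes in a class are at distance at least $2^{-i}=e^{-s}$. By (2.1), the variables $G_Q$ within a class are independent given $\mathcal F_s$.

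Choose $q\in(1,2]$ with $\alpha^2q<2d$, and put $\delta=(q-1)(d-\alpha^2q/2)>0$. The inequality of von Bahr and Esseen (1965) bounds the $q$th absolute moment of a sum of independent centered variables by twice the sum of their $q$th absolute moments. Applying it conditionally within each class, and then using Lemma A.2 for $M$, we get

$$
\mathbb E\big|G-\mathbb E[G\mid\mathcal F_s]\big|^q\le C\sum_{Q\in\mathcal D_i}\mathbb EM_{t_j}(Q)^q\le Ce^{-\delta s}. \tag{A.7}
$$

By (A.6) and (A.7), for every $\eta>0$ and $j\ge j_0(s)$,

$$
\begin{aligned}
\mathbb P\{G<c_*M_\infty(D)\}\le{}&\mathbb P(\omega_j>0.1)+\mathbb P\{3M_s(D)<2M_\infty(D)\}\\
&+\mathbb P\{c_*M_\infty(D)<\eta\}+C\eta^{-q}e^{-\delta s}.
\end{aligned}
$$

Let $j\to\infty$, then $s\to\infty$, and then $\eta\to0$. This proves (A.5).

*Step 3: part 1.* Take $\alpha=2\gamma<\sqrt{2d}$. Then $|U_t|^2=|g|^2e^{(\gamma^2+\beta^2)t}M_t$, and so

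$$
\sum_{B\in\mathcal D_j}\bar S_T(B)^2=\int_DR(x)^2|U_{t_j}(x)|^2dx\ge c\,2^{(\gamma^2+\beta^2)j}\,G .
$$

By (A.5), part 1 holds with $\xi=cc_*M_\infty(D)$.

*Step 4: part 2.* Choose $0<\alpha_1<\alpha<\sqrt{2d}$ with $2\gamma(\sqrt{2d}-\alpha_1)<\varepsilon$. Under the tilt by $M_t(x)$, the variable $X_t(x)$ has law $N(\alpha t,t)$. Hence

$$
\mathbb E\int_D\mathbf 1\{X_{t_j}(x)<\alpha_1t_j\}M_{t_j}(x)\,dx\to0 .
$$

By (A.5), with probability tending to $1$ there is a point $x$ with $|R(x)|\ge1/8$ and $X_{t_j}(x)\ge\alpha_1t_j$. For this point, (2.4) gives

$$
\bar S_T(B_j(x))^2=2^{-dj}R(x)^2|U_{t_j}(x)|^2\ge c\,2^{\{\rho_2-2\gamma(\sqrt{2d}-\alpha_1)\}j}.
$$

The right side exceeds $2^{(\rho_2-\varepsilon)j}$ for large $j$. ∎

### A.5. Proof of Theorem 4.2

*Part 1.* Under $H_0$, the statistic $\mathsf Q_J$ has mean zero. The sums of squares at levels $i$ and $j$ have covariance $2\operatorname{tr}(\Pi_i\Pi_j)=2\cdot2^{d(i\wedge j)}$. Hence

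$$
\operatorname{Var}\mathsf Q_J=2\sum_{i,j}w_iw_j2^{-d|i-j|/2}\le C .
$$

The threshold tends to infinity, so the type I error tends to $0$.

Put $H=\sum_jw_j2^{-dj/2}\Pi_j$. This operator is positive and has norm at most $C$. Let $v=\Pi_JS_T$ and $\mu=\theta^2\langle v,Hv\rangle$. Under $H_1$,

$$
\mathsf Q_J(Z)=\mathsf Q_J(W)+2\theta W(Hv)+\mu .
$$

Given the signal, the middle term is centered with variance $4\theta^2\|Hv\|^2\le C\mu$.

Let $E_j$ be the event in Proposition 4.1(1). Since $w_j2^{\rho_1j}=w_j^2\sqrt{I_J}$,

$$
\mu\ge\xi\,\theta^2\sqrt{I_J}\sum_{j=1}^Jw_j^2\mathbf 1_{E_j}.
$$

For each fixed $j$ we have $w_j\to0$, because $I_J\ge J$. The last sum therefore tends to $1$ in $L^1$. It follows that $\mu/(\theta I_J^{1/4})\to\infty$ in probability, and the type II error tends to $0$.

*Part 2.* The type I error is at most $2\cdot2^{dJ}e^{-J^2/2}$, which tends to $0$.

Apply Proposition 4.1(2) with $\varepsilon/2$. With probability tending to $1$, some $B\in\mathcal D_J$ satisfies $\theta|\bar S_T(B)|\ge2J$. This cube can be chosen as a function of the signal, so the normalized noise on it is standard normal. The test thus rejects with probability tending to $1$. ∎

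### A.6. Proof of Theorem 5.1

Part 1 is Theorem 3.1. For part 2, take $T=\infty$ and keep $\theta$ fixed.

If $\rho_2>0$, the Max Test is asymptotically powerful by Theorem 4.2(2).

Otherwise $\rho_2\le0$ and $\rho_1\ge0$. The first inequality, together with $\gamma<\sqrt{2d}$, gives $\gamma\le\sqrt{2d}-\sqrt d<\sqrt{d/2}$. The second gives $I_J\ge J$. So Theorem 4.2(1) applies.

In both cases there are tests based on the dyadic cubes with arbitrarily small risk. Hence the two laws are singular. ∎

### A.7. Proofs of Theorems 6.1 and 6.2

The second parts follow from Theorem 4.2, since $I_J\asymp I(T)$ and $\gamma_0<\sqrt{d/2}$.

For the first parts, note that $\theta\to0$ in both theorems. Fix $m>0$, take $s=0$, and put $C_1=C_0e^{4\gamma m}$. Condition (3.1) follows from

$$
\dot\phi+\chi(\alpha)\phi+C_1\big(\theta^4e^{2\rho_2t}+\phi^2\big)\le0\qquad\text{on }[0,T]. \tag{A.8}
$$

In each regime we give a solution for all large $T$, with $\phi(0)\to0$.

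*Dense regime.* Take $\alpha=\gamma$, and write $\chi=\chi(\gamma)>0$ and $\delta=\theta^4I(T)$. Then $\delta\to0$. Put

$$
\phi(t)=e^{-\chi t}\Big\{C_1\theta^4\int_t^Te^{2\rho_1u}\,\mathrm du+\delta e^{-\chi t}\Big\}.
$$

By (2.4),

$$
\dot\phi+\chi\phi=-C_1\theta^4e^{2\rho_2t}-\chi\delta e^{-2\chi t}.
$$

Also $\phi(t)\le(C_1+1)\delta e^{-\chi t}$. Thus (A.8) holds once $C_1(C_1+1)^2\delta\le\chi$.

*Sparse regime.* Take $\alpha=\gamma_0\le\gamma$, so that $\chi(\alpha)=0$. Write $\delta=T\theta^2e^{\rho_2T}$, which tends to $0$, and put

$$
\phi(t)=\frac{\delta(2T-t)}{T^2}.
$$

Then $\dot\phi=-\delta/T^2$ and $\theta^4e^{2\rho_2t}+\phi^2\le5\delta^2/T^2$. Thus (A.8) holds once $5C_1\delta\le1$.

*Conclusion.* Let $L$ be the density in (A.3) for $F=E(0,T,m)$. Since $A_0=1$, Proposition 3.2 gives

$$
\mathbb EL^2\le\exp\{\theta^2\|g\|^2+\phi(0)\}=1+o(1).
$$

Put $\epsilon_m=1-\mathbb P\{E(0,\infty,m)\}$. Then $\mathbb EL\ge1-\epsilon_m$, so $\mathbb E(L-1)^2\le2\epsilon_m+o(1)$. The part of $\mathsf P_T$ removed by the truncation has mass at most $\epsilon_m$. Therefore

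$$
\limsup_{T\to\infty}\|\mathsf P_T-\mathsf P_0\|_{\mathrm{TV}}\le\tfrac12\big(\sqrt{2\epsilon_m}+\epsilon_m\big).
$$

By Fact 2.1 and the continuity of $X$, we have $\epsilon_m\to0$ as $m\to\infty$. ∎
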